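# AVERAGES OVER HYPERBOLIC BALLS AND THE CLASS $L\log\log L$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bowen and Radin based their definition of optimally dense packings on an ergodic theorem for averages over hyperbolic balls, valid in $L^p$, $p>1$, about all centers at once. Convergence has since been proved in $L\log L$, and disproved in $L^1$ for the plane. We determine exactly how much integrability is needed. In real and complex hyperbolic space of every dimension the theorem holds in $L\log\log L$ and in no larger Orlicz class. For actions with a spectral gap, and hence for all ergodic actions in the remaining rank one spaces, it holds in $L^1$.

Subject Classification: 37A30, 22D40, 43A85, 52C17

## 0. Introduction

The density of a packing is meant to be a limit of averages over expanding balls. In hyperbolic space a fixed fraction of a large ball lies near its boundary, and such a limit may fail to exist or may depend on the center. Bowen and Radin [BoR] met this difficulty by regarding a packing as a point of a probability space on which the isometry group acts. Extending the ergodic theorem of Nevo and Stein [Nev, NeS], they showed that the ball averages of a function in $L^p$, $p>1$, converge on an *invariant* set of full measure, and so about all centers simultaneously. (See [GoN] for more general averages.)

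The fraction of volume covered is the average of a bounded function. Other quantities, such as the number of bodies per unit volume when there is no smallest body, are averages of unbounded functions. This raises the question of which functions obey the theorem.

Bowen and Nevo [BoN] proved convergence in $L\log L$ for all symmetric spaces of rank one. In the other direction Tao [Tao], adapting a construction of Ornstein [Orn], showed that the analogous theorem for free groups fails in $L^1$, and Bowen and Burton [BoB] did the same for the hyperbolic plane. As far as we know these are the best results to date. They leave open the whole range between $L\log L$ and $L^1$.

We settle the question for every noncompact symmetric space of rank one. The exact class is $L^1$ if the isometry group has Kazhdan's property (T), and $L\log\log L$ if it does not. In the second case we prove a maximal inequality which is sharp up to a constant factor, even for indicator functions.

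The two logarithms have different origins. For a function bounded by $2^m$, only about $m^2$ radii matter in each dyadic range. And $N$ radii in each dyadic range cost only a factor $\log N$ in the weak type inequality. The first fact uses spherical functions, as in [Nev, NeS]. The second uses the horocycle estimate of [BoN], a covering argument in the manner of Córdoba and Fefferman [CoF], and a geometric analogue of the maximum principle of potential theory. The counterexamples use Ornstein's idea of delaying mass, as do [Tao] and [BoB], but replace the iterated gluing by an explicit schedule on a cyclic cover.

## I. Two sources of large averages

Let $\mathbb H$ be real, complex or quaternionic hyperbolic space of dimension $n\ge2$ over its field, or the octonionic plane, scaled so that the largest sectional curvature is $-1$. Let $G$ be the identity component of its isometry group and $K$ the stabilizer of an origin $\mathcal O$. The ball $B(p,r)$ has volume $v(r)=\int_0^rJ$, where $J(r)$ is a constant multiple of $\sinh^ar\,\cosh^{a'}r$. Put $h=a+a'\ge1$; in the real case $h=n-1$. Then

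$$v(r)e^{-hr}\ \text{ has a finite positive limit as } r\to\infty.\tag{1}$$

The letters $C,c$ denote positive constants depending only on $\mathbb H$, unless we say otherwise.

For a function $F$ on $\mathbb H$, let $\beta_rF(p)$ be its average over $B(p,r)$. Functions on a quotient of $\mathbb H$ are averaged by lifting them. The following two examples will be combined in section IV.

**Example 1 (a cusp as a delay).** Suppose a quotient of $\mathbb H$ contains an embedded horoball cusp with compact cross section. Let $Q(s)$ be the set of points of the cusp at depth between $s$ and $s+1$, and put $\psi^s=e^{hs}1_{Q(s)}$. The integral of $\psi^s$ does not depend on $s$. We claim that

$$\beta_{t+s}\psi^s\ge c\,\beta_t\psi^0\qquad(t\ge1,\ s\ge0).\tag{2}$$

The cusp lifts to a disjoint union of horoballs. Fix one of them and a point $p\in\mathbb H$. Translate by $s$ along the geodesic from $p$ toward the center of the horoball. This isometry takes the layer at depth $0$ to the layer at depth $s$, and takes $B(p,t)$ into $B(p,t+s)$. Summing over the horoballs and using (1) gives (2).

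So the effect of a given mass can be postponed by $s$, at the price of multiplying its height by $e^{hs}$.

**Example 2 (a binary schedule).** Suppose $p(t,j)\ge0$ is bounded below as a heat kernel on $\mathbb Z$ would be:

$$p(t,j)\ge c_0t^{-1/2}\qquad\text{whenever } t\ge t_0,\ |j|\le c_0\sqrt t.\tag{3}$$

Put $D=\frac32\max(t_0,4c_0^{-2})$. For an integer $y=\sum_{i<k}y_i2^i$ with binary digits $y_i$, set $\tau(y)=D\sum_i y_i4^i$. Think of releasing a unit mass at each site $y$ at time $\tau(y)$.

If $y_i=1$, there are $2^i$ integers $y'<y$ whose highest digit differing from that of $y$ is the $i$-th. They satisfy $y-y'<2^{i+1}$ and $\frac23D4^i\le\tau(y)-\tau(y')\le\frac43D4^i$. Thus (3) applies to each of them, and

$$\sum p\big(\tau(y)-\tau(y'),\,y-y'\big)\ge c_0\big(\tfrac43D\big)^{-1/2}\sum_iy_i,\tag{4}$$

the sum on the left being over $0\le y'<y$.

At least half of the $2^k$ sites have $\sum y_i\ge k/2$. Each of these sees, at its own time, a density of order $k$, although the mean density is $1$ and all times are below $D4^k$. Graphs which are large in space but small for heat flow are familiar in parabolic potential theory [KaW].

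## II. The functions which have a density

A *system* is a Borel action of $G$ on a standard Borel space $X$ preserving a probability measure $\mu$. Let $\tilde B_r=\{g:d(\mathcal O,g\mathcal O)\le r\}$, and normalize Haar measure so that $\tilde B_r$ has measure $v(r)$. For a Borel function $f$ on $X$ put

$$\beta_rf(x)=\frac1{v(r)}\int_{\tilde B_r}f(gx)\,dg,\qquad f^*=\sup_{r\ge1}\beta_r|f|.$$

The operator $\beta_r$ is self-adjoint on $L^2(\mu)$. The function $\beta_rf$ is $K$-invariant and depends only on the $K$-average of $f$. If $f$ is $K$-invariant and $F(g\mathcal O)=f(g^{-1}x)$, then

$$\beta_rF(g\mathcal O)=\beta_rf(g^{-1}x),\tag{5}$$

so our two uses of $\beta_r$ agree.

### a. Convergence

We need the following known theorem only for bounded functions, for which it goes back to [Nev, NeS].

**Theorem 1 [BoN, Theorem 1.1].** *If $\mu$ is ergodic and $\int|f|\log(2+|f|)\,d\mu<\infty$, then $\beta_rf\to\int f\,d\mu$ almost everywhere as $r\to\infty$.*

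Define
$$\Psi(u)=u\log\log(e^e+u).$$

**Theorem 2.** *For every system, every Borel function $f$ and every $\lambda>0$,*

$$\mu\{f^*>\lambda\}\le C\int_X\Psi(|f|/\lambda)\,d\mu.\tag{6}$$

*If $\mu$ is ergodic and $\int\Psi(|f|)\,d\mu<\infty$, there is a $G$-invariant set $Z$ of full measure such that*

$$\lim_{r\to\infty}\beta_rf(z)=\int_Xf\,d\mu\qquad\text{for all }z\in Z.\tag{7}$$

A system has a *spectral gap* if $\beta_1$ has norm less than $1$ on $L^2_0$, the space of functions of mean zero. In the quaternionic and octonionic cases $G$ has property (T) [Kos], so every ergodic system has a spectral gap.

**Theorem 3.** *If the system has a spectral gap, then $\mu\{f^*>\lambda\}\le C\|f\|_1/\lambda$, with $C$ depending on the gap, and (7) holds on an invariant set of full measure for every $f\in L^1(\mu)$.*

For functions on $\mathbb H$ itself, the weak type $(1,1)$ inequality is due to Strömberg [Str].

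### b. Divergence

In the real and complex cases (6) cannot be improved at any height.

**Proposition 1.** *Let $\mathbb H$ be real or complex. For every sufficiently small $\alpha>0$ there are a lattice $\Gamma<G$ and a Borel set $A\subset G/\Gamma$ such that, for the invariant probability measure $\mu$,*

$$\mu(A)\le\frac{C\alpha}{\log\log(1/\alpha)},\qquad\mu\{(1_A)^*\ge\alpha\}\ge c.$$

**Theorem 4.** *Let $\mathbb H$ be real or complex. Let $\Phi:[0,\infty)\to[0,\infty)$ be Borel, with $\Phi(0)=0$ and $\liminf_{u\to\infty}\Phi(u)/\Psi(u)=0$. Then there are a continuous action of $G$ on a compact metric space, an ergodic invariant probability measure $\mu$, and an integrable $f\ge0$, such that $\int\Phi(f)\,d\mu<\infty$ and*

$$\limsup_{r\to\infty}\beta_rf=\infty\quad\text{almost everywhere.}$$

So in these spaces the condition $\int\Phi(|f|)\,d\mu<\infty$ guarantees (7), for all integrable $f$ in all ergodic systems, if and only if $\liminf_{u\to\infty}\Phi(u)/\Psi(u)>0$.

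### c. Packings with weights

Suppose each $x\in X$ determines, in a Borel way, a locally finite measure $\xi_x$ on $\mathbb H$, with $\xi_{gx}=g_*\xi_x$. For instance $x$ may be a packing by balls of unrestricted radii, and $\xi_x$ may count their centers or measure their surface area.

**Corollary 1.** *Suppose $\mu$ is ergodic and $\int\Psi\big(\xi_x(B(\mathcal O,1))\big)\,d\mu<\infty$. Then for all $x$ in an invariant set of full measure, and all $p\in\mathbb H$,*

$$\lim_{r\to\infty}\frac{\xi_x(B(p,r))}{v(r)}=\frac1{v(1)}\int_X\xi_y(B(\mathcal O,1))\,d\mu(y).$$

*With a spectral gap it suffices that the right side be finite.*

Proof. Let $f_\epsilon(x)=\xi_x(B(\mathcal O,\epsilon))/v(\epsilon)$. The measure $\int\xi_x\,d\mu$ is invariant, hence a multiple of volume, so $\int f_\epsilon\,d\mu$ does not depend on $\epsilon$. If $p=g\mathcal O$, then by (5) and Fubini's theorem $v(r)\beta_rf_\epsilon(g^{-1}x)$ lies between $\xi_x(B(p,r-\epsilon))$ and $\xi_x(B(p,r+\epsilon))$. Apply Theorem 2 or 3 for $\epsilon=1,\frac12,\frac13,\dots$ and use (1). ∎

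## III. Proof of Theorems 2 and 3

For a set $T$ of positive integers write $f^*_T=\sup_{t\in T}|\beta_tf|$. By (1), $f^*\le Cf^*_{\mathbb N}$ for $f\ge0$. Call $T$ *$N$-sparse* if it has at most $N$ elements in each interval $[2^i,2^{i+1})$.

### a. Reducing the number of radii

We recall some standard facts about spherical functions [Hel, Ch. IV]. The radial eigenfunction of the positive Laplacian $\Delta$ with eigenvalue $z(h-z)$ and value $1$ at $\mathcal O$ is

$$\varphi_z(r)=\int e^{-z\,\mathrm{bus}_\omega(q)}\,d\omega,\qquad d(\mathcal O,q)=r.\tag{8}$$

Here $d\omega$ is the uniform probability measure on directions at $\mathcal O$, and $\mathrm{bus}_\omega$ is the Busemann function, so that $|\mathrm{bus}_\omega(q)|\le r$. One has $\varphi_z=\varphi_{h-z}$.

In a unitary representation of $G$, the operator $\beta_t$ vanishes on the orthogonal complement of the $K$-fixed vectors. On the $K$-fixed vectors

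$$\beta_t=\int\hat\beta_t(z)\,dP(z),\qquad\hat\beta_t(z)=\frac1{v(t)}\int_0^t\varphi_z(r)J(r)\,dr,$$

where $P$ is a projection-valued measure on $\Sigma=[0,\frac h2]\cup(\frac h2+i[0,\infty))$. On $L^2$ of a quotient manifold of $\mathbb H$ one also has $\Delta=\int z(h-z)\,dP(z)$.

**Lemma 1.** *There is a Borel function $b$ on $\Sigma$, with $1\le b\le C$ on $[0,\frac14]$ and $b=0$ elsewhere, such that $\beta^0_t=\int b(z)e^{-zt}\,dP(z)$ satisfies*

$$\|\beta_t-\beta_t^0\|\le Ce^{-t/4}\qquad(t\ge1).$$

Proof. By (8), $\varphi_z(r)$ is convex in real $z$, so $0<\varphi_z\le1$ for $0\le z\le h$. Let $0\le z\le\frac14$ and $r\ge1$. The equation $(J\varphi_z')'=-z(h-z)J\varphi_z$ shows that $\varphi_z'$ is bounded. Since $J'/J=h+O(e^{-2r})$, it also gives

$$\Big(\frac d{dr}+z\Big)\Big(\frac d{dr}+h-z\Big)\varphi_z=O(e^{-2r}).$$

Here $z\le\frac14$ and $h-z\ge\frac34$. Integrating twice, we get $\varphi_z(r)=\kappa(z)e^{-zr}+O(e^{-r/2})$ uniformly in $z$, with $\kappa$ bounded. By (8), $\varphi_z(r)\ge e^{-zr}$, so $\kappa\ge1$.

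For all other $z\in\Sigma$, convexity and symmetry give $|\varphi_z|\le\varphi_{\operatorname{Re}z}\le\varphi_{1/4}\le Ce^{-r/4}$.

Finally, $J(r)/v(t)$ is at most $Ce^{h(r-t)}$, and differs from $he^{h(r-t)}$ by $O(e^{-t/2})$ in $L^1[0,t]$. Hence $\hat\beta_t(z)=b(z)e^{-zt}+O(e^{-t/4})$, with $b(z)=h\kappa(z)/(h-z)$ on $[0,\frac14]$. ∎

Since $ze^{-zt/2}\le2/t$, Lemma 1 implies

$$\|\beta_{t-s+4}-\beta_t\|\le Cs/t\qquad(1\le s\le t/2).\tag{9}$$

Also $\hat\beta_1(z)\to1$ as $z\to0$. So if there is a spectral gap, the measure $P$ for $L^2_0$ vanishes on some interval $[0,\delta)$ with $0<\delta\le\frac14$, and

$$\|\beta_t\|_{L^2_0}\le Ce^{-\delta t}\qquad(t\ge1).\tag{10}$$

**Lemma 2.** *For each power of two $m$ there is a $4m^2$-sparse set $T$ such that, for every $f\in L^2(\mu)$,*

$$f^*_{\mathbb N}\le2f^*_T+\mathcal E\quad\text{a.e.},\qquad\text{where }\ \|\mathcal E\|_2\le C2^{-m}\|f\|_2.$$

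Proof. Let $R$ run through $1,2,4,\dots$. If $R\le4m^2$, put all the integers of $[R,2R]$ in $T$. If $R>4m^2$, put in $T$ the multiples of $R/4m^2$ lying in $[R,2R]$.

In the second case, let $q$ be a polynomial of degree at most $m$. Markov's inequality on $[R,2R]$ says that $\max|q'|\le(2m^2/R)\max|q|$. Therefore

$$\max_{[R,2R]}|q|\le2\max_{T\cap[R,2R]}|q|.\tag{11}$$

Let $\pi_j(u)=e^{-u}u^j/j!$ and $f_{R,j}=\int b(z)\pi_j(2zR)\,dP(z)f$. Expanding $e^{-zt}$ about $t=2R$ gives

$$\beta^0_tf=\sum_{j\ge0}\Big(1-\frac t{2R}\Big)^jf_{R,j},\qquad R\le t\le2R.\tag{12}$$

For $j\ge1$, $\pi_j$ is a unimodal function of $\log u$, bounded by $1$, with $\int_0^\infty\pi_j(u)\,du/u=1/j$. So $\sum_R\pi_j(2zR)^2\le C$ uniformly in $j$ and $z$, whence $\|\sup_R|f_{R,j}|\,\|_2\le C\|f\|_2$. Thus

$$\mathcal E_0=\sum_{j>m}2^{-j}\sup_R|f_{R,j}|+\sum_{t>4m^2}|(\beta_t-\beta^0_t)f|$$

has $L^2$ norm at most $C2^{-m}\|f\|_2$.

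Let $R>4m^2$. For almost every $x$, and all integers $t\in[R,2R]$, the number $\beta_tf(x)$ is within $\mathcal E_0(x)$ of the polynomial in $t$ formed by the terms $j\le m$ of (12). By (11) the lemma holds with $\mathcal E=3\mathcal E_0$. ∎

### b. A covering argument

The next lemma is a quantitative form of the argument of [BoN].

**Lemma 3.** *Let $E_1,\dots,E_l\subset X$ be disjoint, with union $E$, and let $r_1,\dots,r_l\ge1$. Then for $q\ge2$,*

$$\mu\Big\{\sum_i\beta_{r_i}1_{E_i}>C_1q\Big\}\le e^{-q}\mu(E),$$

*where $C_1$ depends only on $\mathbb H$.*

Proof. There is a totally geodesic plane of curvature $-1$ through $\mathcal O$, and a one-parameter subgroup $u_\sigma$ of $G$ acting on it by horocyclic translations. It can be parametrized so that $d(\mathcal O,u_\sigma\mathcal O)=r$ when $\sigma=2\sinh(r/2)$.

If $\sigma$ is uniform in $[0,2\sinh(t/2)]$, then $r$ has density $\cosh(r/2)/(2\sinh(t/2))$ on $[0,t]$. For $t\ge1$ this is at least $cJ(r)/v(t)$. A bi-$K$-invariant measure on $G$ is determined by its distribution of distances. So for $f\ge0$, $\beta_tf$ is at most $C$ times the result of averaging $f$ over $K$, then along this segment of the flow $u_\sigma$, then over $K$ again.

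The maximal ergodic theorem for flows now gives $\|f^*\|_p\le Cq\|f\|_p$, where $1/p+1/q=1$. Hence for $f\ge0$

$$\int f\sum_i\beta_{r_i}1_{E_i}\,d\mu\le\int_Ef^*\,d\mu\le Cq\,\mu(E)^{1/q}\|f\|_p.$$

By duality the sum has $L^q$ norm at most $Cq\,\mu(E)^{1/q}$. Apply Chebyshev's inequality. ∎

We come to the maximum principle. It says that a bound for certain sums on the sets which generate them gives a bound everywhere.

**Lemma 4.** *Let $T\subset\mathbb N$ be finite and let $F_t\subset\mathbb H$, $t\in T$, be Borel sets. Suppose that for each $s\in T$*

$$\sum_{t\in T,\ t\ge s}\beta_{t-s+4}1_{F_t}\le\Lambda\quad\text{on }F_s.$$

*Then $\sum_{t\in T}\beta_t1_{F_t}\le C\Lambda$ everywhere.*

Proof. Fix $p\in\mathbb H$ and an integer $j\ge0$. For $t>j$ let

$$F^j_t=\{y\in F_t:\ t-j-1<d(p,y)\le t-j\}.$$

Let $\gamma_\omega$ be the geodesic ray from $p$ in direction $\omega$. For $y\in F^j_s$, define the *shadow* of $(s,y)$ to be $\{\omega:d(\gamma_\omega(s-j),y)\le2\}$. It contains the direction of every point of $B(y,\frac12)$. Its measure is therefore at least $v(\frac12)/v(s-j+\frac12)\ge ce^{-h(s-j)}$.

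Take the values of $s$ in increasing order. At each stage select a maximal family of pairs $(s,y)$ whose shadows are disjoint from each other and from those already selected. By disjointness the selected pairs are finite in number, and $\sum e^{-hs}\le Ce^{-hj}$, the sum being over these pairs.

If $y'\in F^j_t$, the shadow of $(t,y')$ meets that of a selected pair $(s,y)$ with $s\le t$. The triangle inequality along a common ray gives $d(y,y')\le t-s+4$. Consequently

$$\sum_te^{-ht}\operatorname{vol}(F_t^j)\le\sum_{(s,y)\text{ selected}}e^{-hs}\sum_{t\ge s}e^{-h(t-s)}\operatorname{vol}\big(F_t\cap B(y,t-s+4)\big)\le C\Lambda e^{-hj}.$$

Sum over $j$ and use (1). ∎

**Lemma 5.** *Let $T\subset\mathbb N$ be finite, let $E\subset X$ be a $K$-invariant Borel set, and let $f\ge0$ be integrable.*

*i) If $T$ is $N$-sparse, $N\ge2$, there is $E'\subset E$ with*
$$\mu(E\setminus E')\le\mu(E)/N,\qquad\int_{E'}f^*_T\,d\mu\le C(\log N)\|f\|_1.$$

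*ii) If there is a spectral gap, there is $E'\subset E$ with $\mu(E\setminus E')\le\mu(E)/2$ and $\int_{E'}f^*_T\,d\mu\le C\|f\|_1$, where $C$ depends on the gap.*

Proof. All indices below lie in $T$. Partition $E$ into $K$-invariant sets $E_t$ on which $f^*_T=\beta_tf$, and write $e_t=\mu(E_t)$. For a number $\Lambda$ to be chosen, put

$$U_s=\sum_{t\ge s}\beta_{t-s+4}1_{E_t},\qquad E'_s=E_s\cap\{U_s\le\Lambda\},\qquad E'=\bigcup_sE'_s.$$

For each $x$, the sets $F_t=\{g\mathcal O:g^{-1}x\in E'_t\}$ satisfy the hypothesis of Lemma 4, by (5). So $\sum_t\beta_t1_{E'_t}\le C\Lambda$ on $X$, and

$$\int_{E'}f^*_T\,d\mu=\int f\sum_t\beta_t1_{E'_t}\,d\mu\le C\Lambda\|f\|_1.$$

It remains to choose $\Lambda$ so that $E\setminus E'$ is small.

In case ii), (10) gives

$$\sum_s\int_{E_s}U_s\,d\mu\le\mu(E)^2+C\sum_{s\le t}e^{-\delta(t-s)}\sqrt{e_se_t}\le C'\mu(E),$$

and we take $\Lambda=2C'$.

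In case i) we have $U_s\le V_s+W+|Y_s|$, where

$$V_s=\sum_{s\le t\le N^2s}\beta_{t-s+4}1_{E_t},\qquad W=\sum_t\beta_t1_{E_t},\qquad Y_s=\sum_{t>N^2s}(\beta_{t-s+4}-\beta_t)1_{E_t}.$$

A given $t$ occurs in $V_s$ for at most $N(2\log_2N+2)\le2N^2$ values of $s$. Apply Lemma 3, with $q=6\log N$, to $W$ and to each $V_s$. All of these functions are then at most $6C_1\log N$, outside a set of measure at most

$$(2N^2+1)N^{-6}\mu(E)\le\mu(E)/2N.$$

By sparseness, the sum of $s/t$ over the range $t>N^2s$ is at most $C/N$, whether we fix $s$ and sum over $t$ or fix $t$ and sum over $s$. By (9) and the Cauchy–Schwarz inequality,

$$\sum_s\|Y_s\|_2^2\le C\sum_s\Big(\sum_{t>N^2s}\frac st\sqrt{e_t}\Big)^2\le\frac CN\sum_s\sum_{t>N^2s}\frac st\,e_t\le\frac C{N^2}\,\mu(E).$$

So for a suitable constant $C_2$, $\max_s|Y_s|\le C_2$ outside a set of measure at most $\mu(E)/2N$. Take $\Lambda=12C_1\log N+C_2$. ∎

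### c. The maximal inequalities and convergence

**Proof of (6).** We may assume $f\ge0$ and $\int\Psi(f)\,d\mu<\infty$. Let $m_k=2^{2^k}$ and $L_k=2^{m_k}$, so that $L_0=4$. For $k\ge1$ put

$$f_k=f\,1_{\{L_{k-1}<f\le L_k\}},\qquad N_k=4m_k^2.$$

Then $\sum_{k\ge1}1/N_k\le\frac12$, and $\log N_k\le C\log\log(e^e+f)$ wherever $f_k\ne0$.

Apply Lemma 2 to $f_k$ with $m=m_k$. We obtain $N_k$-sparse sets $T_k$ and functions $\mathcal E_k$ with

$$f^*_{\mathbb N}\le4+2\sum_k(f_k)^*_{T_k}+\sum_k\mathcal E_k,\qquad\|\mathcal E_k\|_2\le CL_k^{-1}\|f_k\|_2\le CL_k^{-1/2}\|f\|_1^{1/2}.$$

In particular $\mu\{\sum_k\mathcal E_k>1\}\le C\|f\|_1$.

Now consider $E=\{\sum_k(f_k)^*_{T_k}>1\}$. In bounding its measure we may assume, by monotone convergence, that there are finitely many $k$ and that each $T_k$ is finite. Apply Lemma 5 i) to each pair $f_k,T_k$, always with this same set $E$. The intersection $E''$ of the resulting subsets has measure at least $\mu(E)/2$. Hence

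$$\tfrac12\mu(E)\le\sum_k\int_{E''}(f_k)^*_{T_k}\,d\mu\le C\sum_k(\log N_k)\|f_k\|_1\le C\int\Psi(f)\,d\mu.$$

We have shown that $\mu\{f^*_{\mathbb N}>7\}\le C\int\Psi(f)\,d\mu$. Since $f^*\le Cf^*_{\mathbb N}$ and $\Psi(2u)\le C\Psi(u)$, rescaling $f$ gives (6). ∎

The maximal inequality of Theorem 3 follows from Lemma 5 ii), applied with $E=\{f^*_T>\lambda\}$ and $T=\{1,\dots,l\}$, on letting $l\to\infty$.

**Proof of (7).** The argument is the same for both theorems, since a system with a spectral gap is ergodic. We may assume $f\ge0$. Theorem 1 applies to $\min(f,L)$. By the maximal inequality, $((f-L)_+)^*\to0$ in measure as $L\to\infty$. So (7) holds on a Borel set $Z_0$ of full measure.

For invariance we use the comparison of nearby balls from [BoR]. Let $Z$ be the set of $z$ such that $gz\in Z_0$ for almost every $g$. It is invariant, and has full measure by Fubini's theorem. Given $z\in Z$ and $\epsilon>0$, choose $g\in\tilde B_\epsilon$ with $gz\in Z_0$. Since $\tilde B_{r-\epsilon}\,g\subset\tilde B_r\subset\tilde B_{r+\epsilon}\,g$,

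$$v(r-\epsilon)\beta_{r-\epsilon}f(gz)\le v(r)\beta_rf(z)\le v(r+\epsilon)\beta_{r+\epsilon}f(gz).$$

By (1), every limit point of $\beta_rf(z)$ lies between $e^{-h\epsilon}\int f\,d\mu$ and $e^{h\epsilon}\int f\,d\mu$. Let $\epsilon\to0$. ∎

## IV. Proof of Proposition 1 and Theorem 4

In this section $\mathbb H$ is real or complex. We first find a manifold, with a row of cusps, along which ball averages spread like heat.

### a. A cyclic cover

We use two published facts.

* For $n\ge2$, the non-cocompact lattice $SO(n,1;\mathbb Z)$ has a subgroup of finite index which maps onto a nonabelian free group [Lub].
* For $n\ge2$, there is a non-cocompact arithmetic lattice in $PU(n,1)$ with positive first Betti number [Shi].

**Lemma 6.** *There are a torsion-free non-cocompact lattice $\Gamma<G$ and a surjective homomorphism $\phi:\Gamma\to\mathbb Z$ with the following properties. It vanishes on the fundamental group of some cusp of $M=\Gamma\backslash\mathbb H$, and its cohomology class contains a smooth closed square-integrable $1$-form.*

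Proof. *The real case.* Passing to finite index, we get a torsion-free non-cocompact lattice $\Gamma_0$ and a surjection $\chi$ onto the free group $\mathbb F$ of rank two. Suppose there are $l$ cusps. Their groups are virtually abelian, so their images are cyclic groups $\langle\gamma_i\rangle$.

By residual finiteness there is a normal subgroup $\mathbb F'$, of finite index $d$, modulo which every nontrivial $\gamma_i$ has order at least $l$. The nontrivial subgroups $\mathbb F'\cap g\langle\gamma_i\rangle g^{-1}$, $g\in\mathbb F$, then fall into at most $l\cdot d/l=d$ conjugacy classes in $\mathbb F'$. Since $\mathbb F'$ is free of rank $d+1$, some surjection $\mathbb F'\to\mathbb Z$ kills them all.

Compose this surjection with $\chi$ on $\Gamma=\chi^{-1}(\mathbb F')$. The resulting $\phi$ vanishes on every cusp group, so its class contains a compactly supported form.

*The complex case.* Passing to finite index, we get a torsion-free arithmetic lattice with $b_1>0$ whose cusp groups are lattices in the Heisenberg group. The following remarks apply to its quotient manifold and to all finite covers.

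A homomorphism from a cusp group to $\mathbb R$ is a linear function of the $2n-2$ horizontal coordinates. Its differential has norm $O(e^s)$ at depth $s$, where the cross section has volume $O(e^{-2ns})$. As $n\ge2$, every class in $H^1$ contains a smooth closed $L^2$ form.

Projecting such a form orthogonally to the closure of $dC_c^\infty$ gives a closed and coclosed $L^2$ form in the same class. If a form of this last kind is exact, say $du$, then it is zero. Indeed the truncations $u_L$ of $u$ lie in the Sobolev space $W^{1,2}$, because the volume is finite, and $C_c^\infty$ is dense there. So $\langle du,du_L\rangle=0$ for all $L$.

We now use an argument given for compact quotients in [Ago]. Lift a nonzero closed and coclosed $L^2$ form to $\mathbb H$, and consider the span of its translates by the commensurator of the lattice, which is dense in $G$. If the span were finite dimensional, $G$ would act on it, with a lattice acting trivially. As $G$ is simple, it would act trivially. But there is no nonzero invariant $1$-form. So the span is infinite dimensional.

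Any finitely many of the translates descend to a common finite cover. Hence there is a subgroup $\Gamma$ of finite index with $b_1(\Gamma)>2n-2$. Restriction of $H^1(\Gamma,\mathbb Z)$ to a given cusp group then has a nonzero kernel, and we take $\phi$ to be a primitive element of that kernel. ∎

Fix $\Gamma$ and $\phi$; constants may now depend on this choice. Let $\hat M=\ker\phi\backslash\mathbb H$, and let $S$ generate its deck group over $M$. The form of Lemma 6 lifts to $dw$, where $w\circ S=w+1$ for the appropriate choice of $S$. Each set $\{j\le w<j+1\}$ is a fundamental domain, so

$$\int_{\{|w|\le2\ell\}}(1+|\nabla w|^2)\le C\ell\qquad(\ell\ge1).\tag{13}$$

The cusp on which $\phi$ vanishes lifts to disjoint isometric copies, indexed by $j\in\mathbb Z$ and shifted by $S$. Let $\psi^s_j$ be the function of Example 1 in the $j$-th copy, and write $\psi_j=\psi_j^0=1_{Q_j}$.

**Lemma 7.** *The function $p(t,j)=\langle\beta_t\psi_0,\psi_j\rangle$ satisfies (3) for some $c_0>0$ and $t_0\ge1$.*

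Proof. For real $F\in W^{1,2}(\hat M)$ put $a_j(F)=\langle F,\psi_j\rangle$. Since the $Q_j$ are disjoint, $\sum a_j^2\le C\|F\|_2^2$. Apply the Poincaré inequality on a connected, relatively compact, smooth domain containing $Q_0\cup Q_1$, and on its translates, which have bounded overlap. This gives $\sum(a_{j+1}-a_j)^2\le C\|\nabla F\|_2^2$. By telescoping and the Cauchy–Schwarz inequality,

$$a_0(F)^2\le C\|F\|_2\|\nabla F\|_2,\qquad|a_j(F)-a_0(F)|\le C|j|^{1/2}\|\nabla F\|_2.\tag{14}$$

Let $\nu$ be the spectral measure $\langle P(\cdot)\psi_0,\psi_0\rangle$, and let $\Pi=P([0,\epsilon])$, where $0<\epsilon\le\frac14$. Then $\Delta\le h\epsilon$ on the range of $\Pi$, and $\Delta\ge\epsilon/2$ on its orthogonal complement. We claim that

$$c\sqrt\epsilon\le\nu([0,\epsilon])\le C\sqrt\epsilon.\tag{15}$$

For the upper bound apply (14) to $F=\Pi\psi_0$, for which $a_0(F)=\|F\|_2^2=\nu([0,\epsilon])$.

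For the lower bound take $F=\min\big(1,(2-|w|/\ell)_+\big)$, where $\ell=C_3\epsilon^{-1/2}$ and $C_3$ is large. Then $F=1$ on $Q_0$, and (13) gives $\|F\|_2^2\le C\ell$ and $\|\nabla F\|_2^2\le C/\ell$. The function $F'=F-\Pi F$ satisfies

$$\|\nabla F'\|_2\le\|\nabla F\|_2,\qquad\|F'\|_2\le(2/\epsilon)^{1/2}\|\nabla F\|_2.$$

So (14) gives $a_0(F')^2\le C/C_3$. If $C_3$ is large enough, then

$$\tfrac12\operatorname{vol}(Q_0)\le a_0(\Pi F)=\langle F,\Pi\psi_0\rangle\le C\big(\ell\,\nu([0,\epsilon])\big)^{1/2},$$

which proves (15).

Now let $F_t=\beta^0_t\psi_0$, with $t\ge4$. By Lemma 1 and (15),

$$a_0(F_t)\ge e^{-1}\nu([0,1/t])\ge ct^{-1/2},\qquad\|\nabla F_t\|_2^2\le C\int_{[0,1/4]}ze^{-2zt}\,d\nu(z)\le Ct^{-3/2}.$$

Using (14) and Lemma 1 once more,

$$p(t,j)\ge ct^{-1/2}-C|j|^{1/2}t^{-3/4}-Ce^{-t/4}.$$

This gives (3) when $c_0$ is small and $t_0$ is large. ∎

### b. The counterexamples

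**Proof of Proposition 1.** Let $d_0\ge1$ exceed the diameter of $Q_0$. If $x,x'\in Q_y$, they have lifts within distance $d_0$, so $\beta_{t+d_0}\psi_{y'}(x)\ge c\,\beta_t\psi_{y'}(x')$ for $t\ge1$. Averaging over $x'$ and applying (2), we get

$$\beta_{s+t+d_0}\psi^s_{y'}\ge c\,p(t,y-y')\quad\text{on }Q_y\qquad(s\ge0,\ t\ge1).\tag{16}$$

Take $\tau$ from Example 2, and define

$$F=\sum_{0\le y<2^k}\psi_y^{\tau(y)}.$$

Use (16) with $s=\tau(y')$ and $t=\tau(y)-\tau(y')$, and sum over $y'<y$. By (4), $\beta_{\tau(y)+d_0}F\ge c\sum_iy_i$ on $Q_y$.

The support of $F$ embeds in the finite cover $M_k=\hat M/\langle S^{2^k}\rangle=\Gamma_k\backslash\mathbb H$. So $F$ defines a function $\bar F$ on $M_k$, whose lift to $\hat M$ is at least $F$. With respect to normalized volume $\mu$ on $M_k$,

$$0\le\bar F\le\exp(hD4^k),\qquad\int\bar F\,d\mu\le1,\qquad\mu\{\bar F^*\ge c_1k\}\ge c,$$

where $c_1>0$ and $c$ do not depend on $k$.

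Given a small $\alpha$, put $k=\lfloor\frac12\log\log(1/\alpha)\rfloor$ and $H=c_1k/\alpha$. Then $4^k\le(\log(1/\alpha))^{\log2}$, so $\bar F\le H$ if $\alpha$ is small enough.

The group $K$ acts freely on $G/\Gamma_k$, with quotient $M_k$. Using a Borel section, choose a Borel set $A\subset G/\Gamma_k$ which occupies the proportion $\bar F(x)/H$ of the $K$-orbit over each $x\in M_k$. Then $\mu(A)\le1/H$ and $\beta_r1_A=\beta_r\bar F/H$. These are the required properties. ∎

**Proof of Theorem 4.** Choose $L_j\ge j^2$ with

$$\Phi(L_j)+L_j\le2^{-j}\Psi(L_j),$$

and so large that Proposition 1 applies to $\alpha_j=j/L_j$. We obtain homogeneous spaces $(X_j,\mu_j)$ and sets $A_j\subset X_j$. Since $1/\alpha_j\ge\sqrt{L_j}$,

$$\mu_j(A_j)\le Cj/\Psi(L_j),\qquad\mu_j\{(L_j1_{A_j})^*\ge j\}\ge c.\tag{17}$$

Let $X$ be the product of the one-point compactifications of the $X_j$, with the diagonal action and the product measure $\mu$. This is a continuous action on a compact metric space. Each factor is mixing [HoM], so the product is ergodic.

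Almost every $x=(x_j)$ has $x_j\in A_j$ for only finitely many $j$. Let $f(x)$ be the largest of the corresponding $L_j$, and let $f(x)=0$ if there are none or infinitely many. Then

$$\int\big(\Phi(f)+f\big)\,d\mu\le\sum_j\big(\Phi(L_j)+L_j\big)\mu_j(A_j)\le C\sum_jj2^{-j}<\infty.$$

The events in (17) depend on different coordinates and so are independent. By the Borel–Cantelli lemma, infinitely many of them occur almost surely. Hence $f^*=\infty$ almost everywhere.

Since $f$ is integrable, $\sup_{1\le r\le R}\beta_rf\le(v(R)/v(1))\beta_Rf<\infty$ almost everywhere, for each integer $R$. Therefore $\limsup_{r\to\infty}\beta_rf=\infty$ almost everywhere. ∎

## V. Summary

The ergodic theorem behind optimal density was proved in [BoR] for $L^p$, $p>1$, and almost everywhere convergence was extended in [BoN] to $L\log L$. We have shown that the theorem holds, about all centers, in $L\log\log L$. In real and complex hyperbolic space no larger Orlicz class will do. With a spectral gap, and so always in the quaternionic and octonionic spaces, integrability alone is enough.

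The upper and lower bounds reflect the same mechanism. Mass of height $L$ can be held back for a time of order $\log L$, and $N$ release times can raise the maximal average by a factor of order $\log N$, but no more. We have not treated symmetric spaces of higher rank, since our proof of Lemma 4 uses rank one.
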